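\documentclass[letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}

\title{\bf Tight Bounds for Offline Load Balancing of Temporary Tasks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider assigning $n$ jobs with known arrival and departure times to
unrelated machines so as to minimize the peak load. When all jobs are present
together, this is the classical makespan problem, which has a
$2$-approximation. With departures, Armon, Azar, Epstein, and Regev
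(Algorithmica 2003) gave an approximation scheme for a fixed number of
machines and ruled out ratios below $2$ in general. Randomized rounding gives
the ratio $O(\log n/\log\log n)$. We close this gap: the best achievable ratio
is $\Theta(\log\log n/\log\log\log n)$.

The upper bound is a randomized polynomial-time algorithm for arbitrary job
sizes and intervals. The lower bound assumes that NP has no randomized
quasi-polynomial-time algorithms. It holds already for unit jobs with lists of
allowed machines, whose intervals are pairwise nested or disjoint. For the
same instances, every constant ratio is NP-hard to achieve. The integrality
gap of the natural linear program is also
$\Theta(\log\log n/\log\log\log n)$.
\end{abstract}

\section{Introduction}

Assigning jobs to machines so that no machine is overloaded is one of the
oldest problems in approximation algorithms. In the \emph{unrelated machines}
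model, the size of a job depends arbitrarily on the machine that receives it.
\citet{LST90} gave a $2$-approximation for minimizing the largest load. In
many applications, however, a job occupies its machine only for a while. A
virtual machine is reserved for an afternoon, or a call is routed through a
base station until it ends. Such jobs are called \emph{temporary
tasks}~\citep{ABK94}, and the objective is the largest load on any machine at
any time. We study the offline problem, in which all arrivals and departures
are given and each job must stay on one machine throughout its life.

At any single moment, the jobs that are present form an ordinary makespan
instance. The difficulty is that one assignment must serve all moments.
Suppose there are two machines and three unit jobs. The first job lasts all
day and may use either machine. The second is present in the morning and needs
the first machine, and the third is present in the afternoon and needs the
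second. Each half of the day can be served with load $1$, yet every assignment
has peak load $2$. The question is whether such conflicts cost only a constant
factor or can be made to pile up.

\citet{ARSW02} studied the offline problem on identical machines, where list
scheduling is a $2$-approximation. For unrelated machines, \citet{AAER03} gave
a polynomial-time approximation scheme when the number of machines is fixed.
When that number is part of the input, they showed that no ratio below $2$ is
possible unless P$=$NP. On the other side, the problem is a special case of
vector scheduling with at most $n$ dimensions, so randomized rounding gives
the ratio $O(\log n/\log\log n)$~\citep{HS19}. To our knowledge, neither bound
has been improved, and it has remained open whether a constant ratio is
possible.

We show that it is not, and we determine the optimal ratio up to a constant
factor. Throughout, logarithms are binary and
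\[
 \Lambda(n)=\frac{\log\log n}{\log\log\log n}.
\]

\subsection{Our Results}

\paragraph{No constant ratio, even for unit jobs.}
Section~\ref{sec:hard} shows that, for every constant $H$, it is NP-hard to
distinguish instances with peak load $1$ from instances that require peak load
at least $H$. Under quasi-polynomial reductions, $H$ can be taken to be
$\Omega(\Lambda(n))$. All sizes in these instances are $1$ or $\infty$, so
each single moment is just a bipartite matching problem. The same construction
gives an unconditional integrality gap of $\Omega(\Lambda(n))$ for the natural
linear program.

\paragraph{A matching algorithm.}
Section~\ref{sec:alg} rounds this linear program with loss $O(\Lambda(n))$, an
exponential improvement over randomized rounding. The guarantee does not
depend on the number of machines, the job sizes, or the durations.

Table~\ref{tab:results} lists the bounds. The main text gives the
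constructions and the statements on which they rest, and the appendices
contain the remaining proofs.

\begin{table}[t]
\caption{Offline assignment of $n$ temporary tasks to unrelated machines, with
the number of machines part of the input.}
\label{tab:results}
\centering\small
\begin{tabularx}{\textwidth}{@{}Xlll@{}}
\toprule
 & Previous & This paper & Ref.\\
\midrule
Ratios excluded unless P$=$NP & below $2$ & every constant
 & Thm.~\ref{thm:hard}\\
Ratios excluded unless NP is in randomized quasi-polynomial time
 & below $2$ & $o(\Lambda(n))$ & Thm.~\ref{thm:hard}\\
Approximation ratio & $O(\log n/\log\log n)$ & $O(\Lambda(n))$
 & Thm.~\ref{thm:alg}\\
Integrality gap & $O(\log n/\log\log n)$ & $\Theta(\Lambda(n))$
 & Cor.~\ref{cor:gap}, Thm.~\ref{thm:alg}\\
\bottomrule
\end{tabularx}
\end{table}

\subsection{Related Work}

\paragraph{Temporary tasks.}
Most work on temporary tasks concerns online algorithms. With unknown
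durations and $m$ machines, the optimal competitive ratio under assignment
restrictions is $\Theta(\sqrt m)$~\citep{ABK94,AKPPW97}. Known durations allow
ratios that are logarithmic in $m$ and in the spread of the
durations~\citep{AKPPW97,AAER03}, and \citet{ABE25} considered predicted
durations. Offline, \citet{Hwang26} recently gave an efficient approximation
scheme for a fixed number of identical machines. Deciding whether unit jobs
with lists of allowed machines can be assigned with load $1$ is
NP-complete~\citep{AS87}.

\paragraph{Lower bounds from nested intervals.}
\citet{ANR95} force an online algorithm to a high load by repeatedly
restricting new jobs to machines that it has already loaded. Our instances
contain all branches of such an adversary side by side. Encoding an online
game in one offline family of intervals is a known device in geometric graph
coloring~\citep{KW17}. \citet{CN06} stacked layers of a probabilistically
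checkable proof in nested intervals to show $\Omega(\log\log n)$ hardness for
machine minimization. There, a job chooses among different intervals. In our
problem its interval is the same on every machine, and our algorithm shows
that their lower bound does not carry over. We start instead from the hardness
of hypergraph coloring~\citep{GL18,KS17,Var15}.

\paragraph{Rounding techniques.}
Our algorithm breaks an instance into small pieces by the method of
\citet{Beck91} and \citet{Alon91}, implemented with the algorithm of
\citet{MT10}. On the pieces it uses an exponential potential, as in online
load balancing~\citep{AAFPW97}, and a counting argument of the kind used for
balanced allocations~\citep{ABKU99}. Grouping intervals by their bottleneck is
standard for unsplittable flow on a path~\citep{BSW14}. Our decomposition into
levels is a weighted analogue of the breadth-first layering used to color
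overlap graphs~\citep{Gya85}.

\section{Model and Preliminaries}

There are $n$ jobs and $m$ machines. Job $j$ is \emph{alive} during an
interval $I_j$ and has a nonnegative rational or infinite size $p_{ij}$ on
machine $i$. The machine is \emph{allowed} for $j$ if $p_{ij}<\infty$, and
every job has an allowed machine. The \emph{peak load} of an assignment
$\sigma$ is
\[
 \max_{i,t}\ \sum_{j:\ t\in I_j,\ \sigma(j)=i}p_{ij},
\]
and $\OPT$ is the smallest peak load. In a \emph{unit} instance all sizes are
$1$ or $\infty$. An instance is \emph{laminar} if any two intervals are nested
or disjoint.

Only the sets of jobs that are alive together matter. We may therefore assume
that time is $\{1,\dots,2n\}$ and $I_j=\{s_j,\dots,e_j\}$, with all endpoints
distinct. We may also assume that each job has at most $n$ allowed machines.
Indeed, if a job is not on one of its $n$ cheapest machines, one of those
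machines holds no job at all, and moving the job there does not increase the
peak load.

For a target $T$, the natural linear program $\LP(T)$ asks for $x\ge0$ with
\[
 \sum_i x_{ij}=1\ \ \text{for all }j,\qquad
 \sum_{j:\,t\in I_j}p_{ij}x_{ij}\le T\ \ \text{for all }i,t,\qquad
 x_{ij}=0\ \ \text{if }p_{ij}>T.
\]
It is feasible for $T\ge\OPT$. Most of our algorithm works with solutions from
which the sizes have been removed.

\begin{definition}[Fractional instance]
A \emph{fractional instance} gives each job $j$ an interval $I_j$ and a
probability vector $x_j=(x_{ij})_i$ with support $N(j)$. Its \emph{density} is
$\max_{i,t}\sum_{j:\,t\in I_j}x_{ij}$. A \emph{rounding} chooses
$\sigma(j)\in N(j)$ for each job. Its \emph{congestion} is the largest number
of jobs alive on one machine at one time.
\end{definition}

\begin{definition}[Clusters]
Two jobs are \emph{adjacent} if their supports intersect. A \emph{cluster} at
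time $t$ is a connected component of the jobs alive at $t$, regarded as a set
of jobs. A fractional instance is \emph{$K$-local} if all clusters and all
supports have size at most $K$. It is \emph{$K$-bounded} if, in addition, each
job belongs to at most $K$ distinct clusters over time.
\end{definition}

For a cluster $Q$, let $M(Q)=\bigcup_{j\in Q}N(j)$. If $Q$ is a cluster at
time $t$, it contains every job alive at $t$ whose support meets $M(Q)$.

We will delete jobs, shrink supports, and split a machine into copies so that
each job that could use it can use exactly one copy. These operations create
no adjacencies, so the new cluster of a job at any time is a subset of its old
cluster and is determined by it. Hence they preserve both $K$-locality and
$K$-boundedness. Machines are split with the following lemma.

\begin{lemma}\label{lem:split}
Let each job $j$ have a weight $y_j\in(0,\beta]$, and let $f(t)$ be the total
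weight alive at time $t$. In polynomial time, the jobs can be partitioned into
one possibly empty \emph{base} group and some \emph{extra} groups so that, at
every time $t$, each group has alive weight at most $2\beta$ and at most
$8f(t)/\beta$ extra groups contain an alive job.
\end{lemma}

\begin{proof}
The class of job $j$ is the least $k\ge0$ with
$\min_{t\in I_j}f(t)\le2^k\beta$. Fix $t$, and consider the nearest time on
each side of $t$, possibly $t$ itself, at which $f\le2^k\beta$. Every
class-$k$ job alive at $t$ is alive at one of these times. Thus class $k$ has
alive weight at most $2^{k+1}\beta$.

Class $0$ is the base group. Divide class $k\ge1$ into $2^{k+1}$ groups by
placing each job, on arrival, in a group of least alive weight. That weight is
at most $\beta$, so no group exceeds $2\beta$. A class $k\ge1$ has a job alive
at $t$ only if $2^{k-1}\beta<f(t)$, and the sum of $2^{k+1}$ over these $k$ is
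at most $8f(t)/\beta$.
\end{proof}

\section{Hardness with Unit Jobs}
\label{sec:hard}

The example in the introduction loses one unit of load because a long job is
placed before it is known which machine will be needed. Our first result
repeats this loss many times, on instances that have peak load $1$ whenever a
given formula is satisfiable.

\begin{theorem}\label{thm:hard}
The following hold for laminar unit instances.
\begin{enumerate}
\item[(i)] For every constant $H\ge2$, it is NP-hard to distinguish $\OPT=1$
from $\OPT\ge H$.
\item[(ii)] There is a quasi-polynomial-time reduction from
\textup{3-SAT} that maps satisfiable formulas to instances with $\OPT=1$ and
unsatisfiable formulas to instances with $\OPT=\Omega(\Lambda(n))$.
\end{enumerate}
In particular, no randomized polynomial-time algorithm has ratio
$o(\Lambda(n))$ unless
$\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}\,n})$.
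\end{theorem}

We reduce from hypergraph coloring. Our hypergraphs carry one probability
measure on their vertices and one on their edges. A hypergraph is
\emph{$2$-colorable} if its vertices can be colored so that every edge
contains both colors. It is \emph{$(\alpha,\eta)$-dense} if every vertex set
of measure at least $\alpha$ contains edges of total measure at least $\eta$.

Let $r\ge1$, $H=2^r$, and $R=rH$. Take hypergraphs $G_s=(V_s,E_s)$ for
$s=1,\dots,R$, whose edges are nonempty sets of at most $q$ vertices. Divide
the indices into $H$ consecutive blocks of length $r$, and let $Z_h$ be the
product of the sets $V_s$ in block $h$. A \emph{box} in $Z_h$ is a product of
one edge from each hypergraph of the block. The instance is as follows.
\begin{itemize}
\item The machines are the points $z=(z_1,\dots,z_H)$ of
$Z_1\times\dots\times Z_H$.
\item The time steps are the sequences $(b_1,\dots,b_H)$, where $b_h$ is a box
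in $Z_h$, in lexicographic order.
\item For every $h$, every sequence of boxes $(b_1,\dots,b_h)$, and every
choice of $z_l\in Z_l$ for all $l\ne h$, there is one unit job of \emph{stage}
$h$. It is alive at the time steps that begin with $(b_1,\dots,b_h)$. Its
allowed machines are those with the chosen coordinates and $z_h\in b_h$.
\end{itemize}
The instance is laminar and has at most $H\prod_s|V_s||E_s|$ jobs. At any
time, each machine is allowed for at most one alive job of each stage.

\begin{lemma}\label{lem:reduction}
If every $G_s$ is $2$-colorable, then $\OPT=1$. If every $G_s$ is
$(\alpha_s,\eta_s)$-dense, where $\eta_s>0$, $\alpha_1=1/2$, and
$\alpha_{s+1}=\alpha_s\eta_s/(2q^r)$, then $\OPT\ge H$.
\end{lemma}

In the first case, the colorings divide the machines into $H$ classes, and
every job has an allowed machine in each class. Each stage can then keep to
its own class. In the second case, suppose that the first $h$ stages have put
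load $h$ on a sizable set of machines. Density provides a box for which many
jobs of the next stage have all their allowed machines in this set. The
instance contains a period for every box, so this box does occur, and a
smaller set of machines reaches load $h+1$.

Each stage raises the measure of the set to a power $H^{O(1)}$. After $H$
stages the measure is $2^{-H^{O(H)}}$. Known hypergraph reductions tolerate
measures as small as $2^{-(\log n)^{\Omega(1)}}$, which gives
$H=\Omega(\Lambda(n))$. Appendix~\ref{app:hard} proves the lemma and chooses
the parameters. Taking every $G_s$ to be a large complete graph gives a bound
that needs no assumption.

\begin{corollary}\label{cor:gap}
There are arbitrarily large laminar unit instances for which $\LP(1)$ is
feasible and $\OPT=\Omega(\Lambda(n))$.
\end{corollary}

\section{A Matching Approximation Algorithm}
\label{sec:alg}

The instances above need $H^{\Omega(H)}$ jobs to interact at one moment, and
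exponentially many moments to ensure that such an interaction occurs. Our
algorithm shows that neither requirement can be avoided.

\begin{theorem}\label{thm:alg}
Given a solution of $\LP(T)$, an assignment with peak load
$O(\Lambda(n))\cdot T$ can be found in expected polynomial time. Consequently,
there is a randomized $O(\Lambda(n))$-approximation algorithm for temporary
tasks on unrelated machines.
\end{theorem}

Lemma~\ref{lem:split} reduces the theorem to rounding a fractional instance of
density $2$. We first round most jobs at random, so that the remaining
clusters have polylogarithmic size. We then round an instance with clusters of
size $K$ with congestion $O(\log K/\log\log K)$. All proofs for this section
are in Appendix~\ref{app:alg}.

\subsection{Making Clusters Small}

Let every job draw a machine, and defer the job if that machine is already
crowded. Deferrals are rare and only locally dependent, so deferred jobs do
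not form large clusters. We need this twice, at different scales, and
therefore state it for bounded instances.

\begin{lemma}\label{lem:shatter}
Let $\Delta$ be sufficiently large and $L=\lceil\log\Delta\rceil$. Consider a
$\Delta$-bounded instance of density at most $\beta$, where
$1/L\le\beta\le2$, and a positive integer $h$ with
$(2\beta)^h/h!\le L^{-30}$. In expected time polynomial in $L$ and the input
size, one can round some of the jobs with congestion at most $h$ and give the
other jobs new vectors, supported within their old supports, that form an
$L^{16}$-local instance of density at most $2\beta$.
\end{lemma}

If the density is small, a counting argument finishes the rounding. We arrange
that a job is placed on top of $h$ others only when a noticeable part of its
fractional mass lies on machines that are equally loaded. Each highly loaded
machine then requires many machines with slightly lower load.

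\begin{lemma}\label{lem:sparse}
Let $H$ be a positive integer. A $K$-local instance of density at most $\beta$
with $K(H\beta)^H<1$ can be rounded in polynomial time with congestion at most
$H$.
\end{lemma}

\begin{corollary}\label{cor:sparse}
There is an absolute constant $C$ such that, for sufficiently large $\Delta$
and $L=\lceil\log\Delta\rceil$, every $\Delta$-bounded instance of density at
most $L^{-1/4}$ can be rounded with congestion at most $C$, in expected time
polynomial in $L$ and the input size.
\end{corollary}

\subsection{Rounding Small Clusters}

At constant density, Lemma~\ref{lem:sparse} gives nothing. In a laminar
instance we could instead process jobs from long to short and keep an
exponential potential for each machine. The potential of a machine would be
constant during the life of the current job, so a single choice would be good
at all times. For general intervals, a machine can be attractive at one end of
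a job and unattractive at the other. The next lemma confines this problem to
sets of jobs that are bounded, and hence within reach of
Corollary~\ref{cor:sparse}.

\begin{lemma}\label{lem:levels}
In polynomial time, the jobs of a $K$-local instance can be partitioned into
\emph{levels} $B_0,B_1,\dots$ with the following properties.
\begin{enumerate}
\item[(a)] Each level, as an instance on its own, is $32K^2$-bounded.
\item[(b)] If $j\in B_\ell$ and $j'\in B_{\ell'}$ are adjacent and
$\ell'\ge\ell+2$, then $I_j\subseteq I_{j'}$ or $I_j\cap I_{j'}=\varnothing$.
\end{enumerate}
\end{lemma}

We treat even and odd levels separately, from the highest level down. By~(b),
each job sees constant potentials and can discard its expensive machines.
Within a level, we split the machines into copies of small density and apply
Corollary~\ref{cor:sparse}. The jobs on extra copies are paid for by the
fractional load, and the potential limits how often base copies are used.

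\begin{proposition}\label{prop:local}
For sufficiently large $K$, every $K$-local instance of density at most $4$
can be rounded with congestion $O(\log K/\log\log K)$, in expected time
polynomial in $\log K$ and the input size.
\end{proposition}

\section{Conclusion}

Departures make load balancing on unrelated machines harder by exactly a
factor of order $\log\log n/\log\log\log n$, under a standard complexity
assumption. The full difficulty is present for unit jobs with laminar
intervals, and the natural linear program is as good as any efficient method
up to a constant factor.

Three questions remain. Can the tight lower bound be based on
P$\,\ne\,$NP alone? Can the algorithm be made deterministic? Finally, what is
the best ratio as a function of the number of machines?

\appendix

\section{Omitted Proofs from Section~\ref{sec:hard}}
\label{app:hard}

\subsection{Proof of Lemma~\ref{lem:reduction}}

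\paragraph{Colorable hypergraphs give peak load one.}
Fix a $2$-coloring of each $G_s$ with colors in $\mathbb F_2$. A point of
$Z_h$ then has a color in $\mathbb F_2^r$, and every box contains points of
all $2^r$ colors. Define the color of machine $(z_1,\dots,z_H)$ as the sum of
the colors of $z_1,\dots,z_H$, and identify the $H$ colors with the $H$
stages. The allowed machines of a stage-$h$ job differ only in $z_h$, which
ranges over a box. Hence one of them has color $h$, and we assign the job
there. Each machine receives jobs of only one stage, and at any time it is
allowed for at most one alive job of that stage. The peak load is $1$.

\paragraph{Removing one coordinate.}
Now suppose that the hypergraphs are dense, and give all products of vertex
sets the product measure. Let $Y=V_{s+1}\times\dots\times V_R$, and let
$A\subseteq V_s\times Y$ have measure at least $2\alpha_s$. The points
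$y\in Y$ whose fiber $\{v:(v,y)\in A\}$ has measure at least $\alpha_s$ form a
set of measure at least $\alpha_s$. Each such fiber contains a random edge of
$G_s$ with probability at least $\eta_s$. By averaging, some $e\in E_s$
satisfies
\begin{equation}\label{eq:coordinate}
 \Pr_{y\in Y}\bigl[e\times\{y\}\subseteq A\bigr]
 \ge\alpha_s\eta_s=2q^r\alpha_{s+1}.
\end{equation}
The right-hand side is at least $2\alpha_{s+1}$, so this step can be repeated
on the next coordinate.

\paragraph{Dense hypergraphs force peak load $H$.}
Fix any assignment of finite peak load. For $h=0,\dots,H$, we construct boxes
$b_1,\dots,b_h$, points $z_1,\dots,z_h$, and a set
$A_h\subseteq Z_{h+1}\times\dots\times Z_H$ of measure at least
$2\alpha_{rh+1}$. They will have the following property: for every $y\in A_h$
and every $l\le h$, machine $(z_1,\dots,z_h,y)$ holds a stage-$l$ job with box
sequence $(b_1,\dots,b_l)$.

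Let $A_0$ be the set of all machines. Given $A_h$, apply
\eqref{eq:coordinate} to the $r$ coordinates of block $h+1$ in turn. This
gives a box $b_{h+1}$ and a set $A'$ of measure at least
$2q^r\alpha_{r(h+1)+1}$ with $b_{h+1}\times A'\subseteq A_h$. For each
$y\in A'$, consider the stage-$(h+1)$ job with box sequence
$(b_1,\dots,b_{h+1})$ and fixed coordinates $z_1,\dots,z_h,y$. It is assigned
to a machine $(z_1,\dots,z_h,z(y),y)$ with $z(y)\in b_{h+1}$. The box has at
most $q^r$ points, so some $z_{h+1}\in b_{h+1}$ equals $z(y)$ on a set
$A_{h+1}\subseteq A'$ of measure at least $2\alpha_{r(h+1)+1}$. Since
$\{z_{h+1}\}\times A_{h+1}\subseteq A_h$, the property holds for $h+1$.

Finally, $A_H$ is a subset of a one-point space and has positive measure, so
it is nonempty. Machine $(z_1,\dots,z_H)$ therefore has load $H$ at time
$(b_1,\dots,b_H)$. \qed

\subsection{Proof of Theorem~\ref{thm:hard}}

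We use two known results. The first is the two-color, $4$-uniform case of the
main theorem of \citet{GL18}.

\begin{theorem}[\citealp{GL18}]\label{thm:GL}
For every $\alpha>0$ there are $\eta>0$ and a polynomial-time reduction from
\textup{3-SAT} to hypergraphs with edges of size at most $4$, such that
satisfiable formulas give $2$-colorable hypergraphs and unsatisfiable formulas
give $(\alpha,\eta)$-dense hypergraphs.
\end{theorem}

\begin{theorem}[\citealp{KS17,Var15}]\label{thm:KSV}
There are a constant $c>0$ and a quasi-polynomial-time reduction from
\textup{3-SAT} to hypergraphs $(V,E)$ with edges of size at most $8$ and the
following properties, where $N=|V|+|E|$. Satisfiable formulas give
$2$-colorable hypergraphs. For unsatisfiable formulas, every vertex set of
measure $\alpha$ contains edges of total measure at least
$\alpha^8-2^{-(\log N)^c}$.
\end{theorem}

The hypergraph here is that of \citet[Section~3]{Var15}, with the measures
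given by the queries of the verifier. The result is stated there for
independent sets, but the soundness proof in Section~3.2 of that paper
establishes the inequality above. For an arbitrary set of measure $\alpha$, it
writes the measure of the edges inside the set as
$\Theta_0+\Theta_1+\Theta_2$. It shows that $\Theta_0\ge\alpha^8$,
$|\Theta_1|\le\delta$, and $|\Theta_2|\le2^{-k/2-1}$, where $\log(1/\delta)$
and $k$ are $(\log N)^{\Omega(1)}$. Independence is used only to set the sum
to zero.

\begin{proof}[Proof of Theorem~\ref{thm:hard}(i)]
We may assume that $H=2^r$. Set $q=4$ and $\alpha_1=1/2$. For
$s=1,\dots,R$, apply Theorem~\ref{thm:GL} with $\alpha_s$ to the given formula
to obtain $G_s$ and $\eta_s$, and set
$\alpha_{s+1}=\alpha_s\eta_s/(2q^r)$. All these parameters are constants, so
the instance has polynomial size. Lemma~\ref{lem:reduction} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}(ii)]
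Let every $G_s$ be the hypergraph of Theorem~\ref{thm:KSV}. By padding the
formula, we may assume that $N$ is large. Choose the largest $r$ for which
$R=r2^r$ satisfies $18^R\le(\log N)^c$. Then $R=O(\log\log N)$ and
$H=\Theta(\Lambda(N))$.

Set $q=8$ and $\eta_s=\alpha_s^8/2$, and define $\alpha_s$ as in
Lemma~\ref{lem:reduction}. The numbers $u_s=\log(1/\alpha_s)$ satisfy $u_1=1$
and $u_{s+1}=9u_s+3r+2$. Hence $u_{s+1}+r\le9(u_s+r)$, and
$u_s\le(r+1)9^{s-1}$. For $s\le R$ this gives
\[
 8u_s+1\le(r+1)9^R\le18^R\le(\log N)^c,
\]
that is, $2^{-(\log N)^c}\le\alpha_s^8/2$. If the formula is unsatisfiable,
$G_s$ is therefore $(\alpha_s,\eta_s)$-dense, and $\OPT\ge H$. If it is
satisfiable, $\OPT=1$.

The instance has size $N^{O(R)}$, which is quasi-polynomial in the size of the
formula. Moreover, $\log n\le(\log N)^2$ for large $N$, so
$\Lambda(n)=O(\Lambda(N))$ and $H=\Omega(\Lambda(n))$.
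\end{proof}

\subsection{Proof of Corollary~\ref{cor:gap}}

Fix $r$, set $q=2$ and $\eta_s=\alpha_s^2/2$, and define $\alpha_s$ as in
Lemma~\ref{lem:reduction}. Let every $G_s$ be the complete graph on
$N=2/\alpha_R$ vertices, with uniform measures. A set of $a\ge\alpha_sN\ge2$
vertices contains a fraction $a(a-1)/(N(N-1))\ge\alpha_s^2/2$ of the edges.
Hence $\OPT\ge H$.

Every job has exactly $2^r=H$ allowed machines, and each machine is allowed
for at most $H$ alive jobs. Spreading each job evenly therefore solves
$\LP(1)$. Finally, $u_s=\log(1/\alpha_s)$ satisfies $u_{s+1}=3u_s+r+2$, so
$\log N=O(r3^R)$. Since $n\le HN^{3R}$, we have
$\log\log n=O(R)=O(H\log H)$, and thus $H=\Omega(\Lambda(n))$. \qed

\section{Omitted Proofs from Section~\ref{sec:alg}}
\label{app:alg}

We use the algorithmic local lemma of \citet{MT10} in the following form.
Suppose that each of a set of bad events is determined by some independent
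random variables, has probability at most $p$, and shares variables with at
most $b\ge1$ other events. If $ep(b+1)\le1$, then repeatedly resampling the
variables of a bad event that occurs leads to an outcome with no bad event.
The expected number of resamplings is at most the number of events. In both
applications below, there are polynomially many events and each can be checked
in polynomial time.

\subsection{Proof of Lemma~\ref{lem:shatter}}

\paragraph{Making supports small.}
Let $D=L^3$. Each job $j$ draws $D$ independent samples from $x_j$, and
$y_{ij}$ is the fraction of its samples that equal $i$. For each cluster $Q$
and each $i\in M(Q)$, let the bad event be that more than $2\beta D$ samples
of jobs in $Q$ equal $i$. The jobs of $Q$ are alive together, so the expected
number is at most $\beta D$. By the Chernoff bound, the event has probability
at most $e^{-\beta D/3}\le e^{-L^2/3}$.

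An event involves at most $\Delta$ jobs. A job lies in at most $\Delta$
clusters, each with at most $\Delta^2$ machines. Thus an event shares
variables with at most $\Delta^4$ others, and for large $\Delta$ we can avoid
all bad events.

The resulting instance $y$ is $\Delta$-bounded and has density at most
$2\beta$. From now on, supports, adjacency, and clusters refer to $y$. Each
support has at most $D$ machines, and each machine is in the support of at
most $2\beta D\le4D$ jobs alive at any one time. Put $d=L^7\ge4D^2$. Then
\begin{equation}\label{eq:degree}
 \text{for every job $u$ and time $t$, at most $d$ jobs alive at $t$ have a
 support that meets $N(u)$.}
\end{equation}

\paragraph{Drawing and deferring.}
Each job $j$ independently draws a machine $\tau(j)$ from $y_j$. Call $j$
\emph{deferred} if at least $h$ other jobs alive at time $s_j$ also drew
$\tau(j)$. Assign every job that is not deferred to its draw. Among the
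assigned jobs alive on one machine at one time, the last to arrive saw all the
others and was not deferred. So the congestion is at most $h$.

Given $\tau(j)$, a union bound over sets of $h$ other jobs shows that $j$ is
deferred with probability at most $(2\beta)^h/h!\le L^{-30}$. This event
depends only on the draws of the set $U(j)$ of jobs alive at $s_j$ whose
support meets $N(j)$. Note that $j\in U(j)$, and $|U(j)|\le d$ by
\eqref{eq:degree}.

\paragraph{Large deferred components are unlikely.}
For a cluster $Q$, let $\Gamma_Q$ be the graph on $Q$ that joins $j$ and $j'$
when $U(j)\cap U(j')\ne\varnothing$. Two applications of \eqref{eq:degree}
show that its maximum degree is at most $d^2$. Adjacent jobs of $Q$ are joined
in $\Gamma_Q$, because the earlier one belongs to both sets. Let the bad event
for $Q$ be that some connected subset of $\Gamma_Q$ with at least $L(d^2+1)$
jobs is entirely deferred.

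Such a subset contains a set $W$ of $L$ jobs that is independent in $\Gamma_Q$
and connected in the square of $\Gamma_Q$. To find $W$, start from one job of
the subset and repeatedly add a job of the subset at distance exactly two from
those already chosen. By connectivity, this is possible until the chosen jobs
and their neighbors cover the subset, which requires at least $L$ chosen jobs.

The square of $\Gamma_Q$ has maximum degree at most $d^4$, so it has at most
$\Delta(ed^4)^L$ connected sets of size $L$. The jobs of an independent set
have disjoint sets $U(j)$ and are therefore deferred independently. Hence, for
large $\Delta$, the bad event has probability at most
\[
 \Delta\,(ed^4L^{-30})^L=\Delta\,(e/L^2)^L\le\Delta^{-9}.
\]

The event depends on at most $\Delta d$ draws. A job $u$ belongs to $U(j)$
only if $u$ and $j$ share a cluster. This holds for at most $\Delta^2$ jobs
$j$, each of which lies in at most $\Delta$ clusters. Thus an event shares
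variables with at most $\Delta^4d\le\Delta^5$ others, and we can avoid all bad
events.

Every cluster of the instance formed by the deferred jobs is then a connected
subset of some $\Gamma_Q$, and so has fewer than $L(d^2+1)\le L^{16}$ jobs.
The supports have size at most $L^3$, and the density is at most $2\beta$.
\qed

\subsection{Proofs of Lemma~\ref{lem:sparse} and Corollary~\ref{cor:sparse}}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
Process the jobs in order of arrival. When $j$ is processed, for $t\in I_j$
and $1\le h\le H$, let $S_h(t)$ be the set of machines that already hold at
least $h$ jobs alive at $t$. These jobs all arrived before $s_j$, so $S_h(t)$
can only shrink as $t$ increases. Let $F_h$ be the largest of the sets
$S_h(t)$, $t\in I_j$, that have $x_j$-mass less than $1/H$. If there is none,
let $F_h=\varnothing$. The union of $F_1,\dots,F_H$ has mass less than $1$, so
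we can choose $\sigma(j)\in N(j)$ outside it. This ensures that
\begin{equation}\label{eq:justified}
 \sigma(j)\in S_h(t)\quad\Longrightarrow\quad
 \sum_{i\in S_h(t)}x_{ij}\ge\frac1H
 \qquad(t\in I_j,\ 1\le h\le H).
\end{equation}

Fix a time $t$ and a cluster $Q$ at that time. Let $n_h$ be the number of
machines of $M(Q)$ that end up with at least $h$ jobs alive at $t$. Then
$n_1\le K$. Let $h\le H$, and from each machine counted by $n_{h+1}$ take the
$(h+1)$st of these jobs in order of arrival. By \eqref{eq:justified}, each of
the $n_{h+1}$ chosen jobs has mass at least $1/H$ on the machines counted by
$n_h$. Those machines carry total mass at most $\beta n_h$ at time $t$. Hence
$n_{h+1}\le H\beta n_h$, and $n_{H+1}\le K(H\beta)^H<1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sparse}]
Apply Lemma~\ref{lem:shatter} with $\beta=L^{-1/4}$ and $h=121$. This is valid
because $(2\beta)^{121}\le L^{-30}$ for large $L$. The remaining instance is
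$L^{16}$-local with density at most $2\beta$. Lemma~\ref{lem:sparse} applies
to it with $H=65$, since $L^{16}(130\beta)^{65}=130^{65}L^{-1/4}<1$ for large
$L$. Thus $C=186$ suffices.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:levels}}

For distinct jobs, draw an arc $j'\to j$ if $j$ belongs to the cluster of $j'$
at time $s_{j'}$ or at time $e_{j'}$. Every job has at most $2K$ outgoing
arcs. Let $w(j)$ be the sum of $(4K)^{-k}$ over all directed walks that end at
$j$, where $k\ge0$ is the length of the walk. There are at most $n(2K)^k$
walks of length $k$, so $1\le w(j)\le2n$. These numbers satisfy
\begin{equation}\label{eq:weights}
 w(j)=1+\frac1{4K}\sum_{j'\to j}w(j').
\end{equation}
The linear map on the right has $\ell_1$ operator norm at most $1/2$, so this
system has a unique solution, which can be computed in polynomial time. Let
$B_\ell=\{j:(4K)^\ell\le w(j)<(4K)^{\ell+1}\}$.

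\paragraph{Distant levels do not overlap partially.}
By \eqref{eq:weights}, an arc $j'\to j$ implies $w(j')<4Kw(j)$. So the level
of $j'$ exceeds that of $j$ by at most one. Let $j$ and $j'$ be as in~(b). If
$I_j$ contained an endpoint of $I_{j'}$, the two jobs would be in one cluster
at that time, giving an arc $j'\to j$. Hence $I_j$ contains neither endpoint,
and it is contained in $I_{j'}$ or disjoint from it.

\paragraph{Each level is bounded.}
Fix a job $j$. Every job $j'$ in its level has $w(j')>w(j)/(4K)$. By
\eqref{eq:weights}, fewer than $16K^2$ of these jobs have an arc to $j$.

Let $Q(t)$ be the cluster of $j$ at time $t$ in the instance formed by its
level, and let $t,t+1\in I_j$. If all jobs of $Q(t)$ are alive at $t+1$ and
all jobs of $Q(t+1)$ are alive at $t$, then $Q(t)=Q(t+1)$. Otherwise, some
$j'\in Q(t)$ has $e_{j'}=t$, or some $j'\in Q(t+1)$ has $s_{j'}=t+1$. In both
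cases $j'\ne j$ and $j'\to j$. Each such $j'$ accounts for at most two
changes, so $Q(t)$ takes at most $32K^2$ values. The level is also $K$-local,
which proves~(a). \qed

\subsection{Proof of Proposition~\ref{prop:local}}

Set
\[
 \Delta=32K^2,\qquad L=\lceil\log\Delta\rceil,\qquad
 \lambda=\lceil L^{1/4}\rceil,\qquad \beta=\frac1{8\lambda}.
\]
First, if a job has $x_{ij}>\beta$ for some $i$, assign it to such a machine
and remove it. This causes congestion at most $4/\beta=32\lambda$. All
remaining entries are at most $\beta$. Partition the remaining jobs into
levels by Lemma~\ref{lem:levels}. It suffices to round the even levels and the
odd levels separately. Fix one parity, and process its levels in decreasing
order.

\paragraph{Copies and potentials.}
For each level $B$ and machine $i$, apply Lemma~\ref{lem:split} to the jobs
$j\in B$ with $i\in N(j)$, using the weights $x_{ij}$. Make one copy of $i$
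for each group. Let $f_{i,B}(t)$ be the total weight of these jobs alive at
$t$, and let $g_{i,B}(t)\le2\beta$ be the part in the base group. Once $B$ has
been rounded, let $a_{i,B}(t)$ be $1$ if the base copy has received a job
alive at $t$, and $0$ otherwise. The potential of machine $i$ at time $t$ is
\begin{equation}\label{eq:potential}
 \varphi_i(t)=\prod_{B\text{ already rounded}}
 \lambda^{a_{i,B}(t)}\bigl(1-2\lambda g_{i,B}(t)\bigr).
\end{equation}
Since $2\lambda g_{i,B}(t)\le4\lambda\beta=1/2$, all factors are positive.

\paragraph{Rounding one level.}
Let $B$ be the next level, $j\in B$, and $i\in N(j)$. The value
$\varphi_i(t)$ depends only on which jobs from previously rounded levels with
$i$ in their support are alive at $t$. By Lemma~\ref{lem:levels}(b), this set
of jobs is the same for all $t\in I_j$. So $\varphi_i$ is constant on $I_j$.
Let the cost $c_{ij}$ be this constant if $j$ is in the base group of $i$, and
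$0$ otherwise. Write $\bar c_j=\sum_ix_{ij}c_{ij}$.

By Markov's inequality, the machines with $c_{ij}\le2\bar c_j$ have $x_j$-mass
at least $1/2$. Condition $x_j$ on these machines, and regard the copies as
separate machines. The resulting instance on $B$ is $\Delta$-bounded by
Lemma~\ref{lem:levels}(a). Its density is at most $4\beta\le L^{-1/4}$. Round
it by Corollary~\ref{cor:sparse}, with congestion at most $C$ on each copy.

\paragraph{The potential of a cluster does not increase.}
Fix a time $t$ and a cluster $Q$ at that time, in the instance that was
partitioned into levels. We omit $t$ from the notation, and let $\varphi_i$
and $\varphi_i'$ be the potentials before and after rounding $B$. A machine
$i\in M(Q)$ with $a_{i,B}=1$ has received a job of $B\cap Q$ at cost
$\varphi_i$. Therefore
\[
 \sum_{i\in M(Q)}a_{i,B}\,\varphi_i
 \le\sum_{j\in B\cap Q}c_{\sigma(j)j}
 \le2\sum_{j\in B\cap Q}\bar c_j
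 =2\sum_{i\in M(Q)}g_{i,B}\,\varphi_i.
\]
By \eqref{eq:potential},
$\varphi_i'\le\varphi_i-2\lambda g_{i,B}\varphi_i+\lambda a_{i,B}\varphi_i$.
Summing over $M(Q)$ and using the preceding inequality gives
$\sum_{i\in M(Q)}\varphi_i'\le\sum_{i\in M(Q)}\varphi_i$. The initial sum is
$|M(Q)|\le K^2$, so every potential stays at most $K^2$.

\paragraph{Bounding the congestion.}
Fix $i$ and $t$, and let $A=\sum_Ba_{i,B}(t)$. We have
$\sum_Bg_{i,B}(t)\le\sum_Bf_{i,B}(t)\le4$, and $1-z\ge e^{-2z}$ for
$0\le z\le1/2$. Thus \eqref{eq:potential} gives
$\lambda^Ae^{-16\lambda}\le K^2$. Since $\lambda=\Theta((\log K)^{1/4})$,
\[
 A\le\frac{2\ln K+16\lambda}{\ln\lambda}
 =O\!\left(\frac{\log K}{\log\log K}\right).
\]
The base copies of $i$ hold at most $CA$ jobs alive at $t$. By
Lemma~\ref{lem:split}, its extra copies hold at most
$C\sum_B8f_{i,B}(t)/\beta\le256C\lambda$ such jobs. Adding the two parities
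and the initial $32\lambda$ proves the bound. There are at most $n$ nonempty
levels, so the potentials are rationals of polynomial length and the expected
running time is as claimed. \qed

\subsection{Completing the Proof of Theorem~\ref{thm:alg}}

A job that has size zero on some machine can be assigned there and removed. So
assume that all sizes are positive, and scale them so that $T=1$.

For each machine $i$ and integer $k\ge0$, consider the jobs with $x_{ij}>0$
and $2^{-k-1}<p_{ij}\le2^{-k}$. Let $f_{i,k}(t)$ be the sum of $x_{ij}$ over
those alive at $t$. The constraints of $\LP(1)$ give
$\sum_k2^{-k}f_{i,k}(t)\le2$. For each pair $(i,k)$ that has such jobs, apply
Lemma~\ref{lem:split} with $\beta=1$ and make a copy of $i$ for each group.
This yields a fractional instance of density at most $2$. It has $n$ jobs,
supports of size at most $n$, and $2n$ time steps, so it is $2n$-bounded.

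Apply Lemma~\ref{lem:shatter} with $\beta=2$ and $\Delta=2n$, increasing
$\Delta$ to a sufficiently large constant if necessary. The condition
$4^h/h!\le L^{-30}$ holds for some $h=O(\log L/\log\log L)$. The remaining
jobs form an $L^{16}$-local instance of density at most $4$.
Proposition~\ref{prop:local} rounds it with congestion
$O(\log L/\log\log L)$. Since $L=O(\log n)$, the total congestion $H$ on each
copy is $O(\Lambda(n))$.

At time $t$, at most $1+8f_{i,k}(t)$ copies belonging to $(i,k)$ hold an alive
job. The load of machine $i$ is therefore at most
\[
 \sum_{k\ge0}2^{-k}H\bigl(1+8f_{i,k}(t)\bigr)\le H(2+16)=18H.
\]

Finally, let $p^*=\max_j\min_ip_{ij}$, so that $p^*\le\OPT\le np^*$. Solve
$\LP(2^kp^*)$ for $k=0,\dots,\lceil\log n\rceil$. The smallest feasible target
is at most $2\OPT$, and rounding its solution gives an
$O(\Lambda(n))$-approximation. \qed

\end{document}
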